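\documentclass[12pt]{amsart}
\usepackage{enumerate,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\colim}{colim}
\newcommand{\Chq}{\widehat{\Ch}{}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\eu}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\begin{abstract}
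For every prime $p$, we construct all the homological Steenrod operations on the Chow groups modulo $p$ of separated schemes of finite type over a regular base. The base may have any characteristic, and may be ramified of mixed characteristic. We prove the Wu formula and the Adem relations, and show that regularity of the base cannot be dropped. As an application, we compute the Steenrod squares of a singular variety in characteristic two by means of its Nash blow-up.
\end{abstract}
\title{Steenrod operations for Chow groups over a regular base}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
The classical constructions of the Steenrod operations on Chow groups modulo $p$ (\cite{Bro,Boi,EKM}) use the cyclic permutation of the factors of $X^p$, and require a base field of characteristic not $p$. Over an arbitrary field, Haution \cite{H1} constructed the first homological Steenrod square, with values in the Chow group modulo two and torsion. He later obtained the first $p-1$ operations modulo torsion \cite{H2}, and the first square without discarding torsion \cite{H3}.

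The subsequent progress took place in motivic cohomology. Primozic \cite{Pri} constructed all the operations for smooth varieties in characteristic $p$, Annala and Elmanto \cite{AE} obtained the expected relations in all bidegrees, and Bachmann and Hopkins \cite{BH} determined the motivic Steenrod algebra over any base. Over a field or a Dedekind ring, one can pass from such results to singular schemes by using cohomology with supports in a smooth scheme. Over a general regular base this would require an absolute purity theorem, which these papers do not provide.\\

We give here a direct construction over a general regular base. By a \emph{base} we mean a regular separated noetherian scheme $S$ of finite Krull dimension. It need not be excellent, unramified, or of finite type over anything. An \emph{$S$-variety} is a separated $S$-scheme of finite type. We write $\Ch$ for the Chow group modulo $p$, and $\omega$ for the multiplicative characteristic class such that $\omega(L)=1+c_1(L)^{p-1}$ for a line bundle $L$.

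\begin{theorem}\label{th:main}
Let $p$ be a prime. For every base $S$ and every $S$-variety $X$ there are homomorphisms
\[
\St_i \colon \Ch_d(X) \to \Ch_{d-i(p-1)}(X), \qquad i\geq 0,
\]
with $\St_0=\id$, which together with their sum $\St$ have the following properties.
\begin{enumerate}[(a)]
\item If $f$ is a proper morphism, then $\St\circ f_*=f_*\circ\St$.
\item If $f$ is smooth and quasi-projective, then $\St\circ f^*=\omega(-T_f)\circ f^*\circ\St$.
\item If $i^!$ is a refined Gysin map of a regular closed embedding with normal bundle $N$, then $\St\circ i^!=\omega(N)\circ i^!\circ\St$.
\item We have $\St[S]=[S]$, and $\St$ commutes with the pull-back along any flat morphism of bases $S'\to S$.
\item The Adem relations hold: for $0<i<pj$,
\[
\St_i\St_j=\sum_k(-1)^{i+k}\binom{(p-1)(j-k)-1}{i-pk}\St_{i+j-k}\St_k.
\]
\item If $S$ is the spectrum of a field, then $\St(x\times y)=\St(x)\times\St(y)$.
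\end{enumerate}
\end{theorem}

In particular $\St[X]=\omega(-T_{X/S})[X]$ when $X$ is a quasi-projective local complete intersection over $S$. When $p=2$ and $S$ is the spectrum of a field, $\St_1$ lifts the operation of \cite{H1} (Remark~\ref{rem:compare}).

We work first over $\Z$, where we replace $X^p$ by the scheme of morphisms $\mu_p\to X$, and then follow Brosnan's equivariant method \cite{Bro}. That there should be a power operation based on $\mu_p$ was suggested in \cite[Remark~1.3]{AE}. The scheme of morphisms may have excess dimension and does not preserve properness; a dimension count (Theorem~\ref{th:vanish}) overcomes both difficulties. We reach the general base through a lifting theorem for regular rings (Theorem~\ref{th:lift}). No motivic homotopy theory, resolution of singularities or alteration enters the construction.\\

The construction is explicit. Over a perfect field of characteristic two, it identifies $\St[Z]$ with the Segre class of the Nash tangent bundle of $Z$ (Theorem~\ref{th:nash}). We also show that the theorem does not extend to singular bases: already $\St_1$ fails to exist over some factorial local ring of dimension two (Proposition~\ref{prop:counter}). We do not prove that the properties above characterize the operations, and we compare them with earlier ones only to the extent of Remark~\ref{rem:compare}.

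\section{Notations}
\paragraph{\bf Chow groups}
The dimension of an integral $S$-variety $V$ whose generic point lies over $s\in S$ is $\operatorname{trdeg}(\kappa(V)/\kappa(s))-\dim\Oc_{S,s}$. Over $\Z$ this is the Krull dimension minus one. With this grading, the results of \cite[Chapters~1--6]{Ful} not involving external products hold for $S$-varieties (\cite[\S20.1]{Ful}), and external products exist over $\Z$ (\cite[\S20.2]{Ful}). A flat morphism of bases induces a graded pull-back, compatible with push-forwards, pull-backs and Gysin maps (\cite[Chow Homology, Change of base scheme]{Stacks}). For a section $s$ of a vector bundle, $s^!$ is the refined Gysin map to its zero scheme.

A \emph{prime base} is $\Spec\Z$, or $\Spec\F_\ell$ for a prime $\ell$. An integral $\Z$-variety dominates a unique prime base, and is generically smooth over it.\\

\paragraph{\bf Equivariant Chow groups}
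Let $G=\mu_p$ over $\Z$, and $\Gamma=G^r$ with $r\in\{1,2\}$. The case $r=2$ serves only for the Adem relations. A \emph{$\Gamma$-variety} is a quasi-projective $\Z$-variety $Y$ with a $\Gamma$-action. As in \cite{EG}, we set
\[
Y_n=\big(Y\times(\A^n-0)^r\big)/\Gamma, \qquad \Ch^\Gamma_m(Y)=\Ch_{m+rn}(Y_n)\quad\text{for $n$ large.}
\]
These groups form a module over $\F_p[u]$, where $u=(u_1,\dots,u_r)$ are the first Chern classes of the standard characters. The smooth variety $Q_n=(\A^n-0)/G$ is the complement of the zero section in $\Oc(-p)$ over $\PP^{n-1}$. Hence $\Ch^\Gamma(Y)=\Ch(Y)[u]$ when the action is trivial.

The \emph{transfer} $\Ch_m(Y)=\Ch^G_m(G\times Y)\to\Ch^G_m(Y)$ is the push-forward along the action. Its image is killed by $u$. We denote its cokernel by $\Chq_m(Y)$. Transfers commute with equivariant proper push-forwards, flat pull-backs and refined Gysin maps. So the groups $\Chq$ inherit these maps, and the right exact localization sequence.

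Let $\rho$ be the sum of the non-trivial characters of $\Gamma$, and $q\in\F_p[u]$ its top Chern class. For a vector bundle $E$ on a variety with trivial action, let $\eu(E)$ be the top Chern class of $E\otimes\rho$. It becomes invertible when $q$ is inverted. For $r=1$ we write $w=q=-u^{p-1}$. Then $\eu(L)=w+c_1(L)^{p-1}$, so that $\eu$ specializes to $\omega$ at $w=1$.\\

\paragraph{\bf Weil restriction}
For a quasi-projective $\Z$-variety $X$, the functor $T\mapsto X(G\times T)$ is represented by a $G$-variety $R(X)$. The functor $R$ preserves fiber products, open and closed embeddings, vector bundles and smooth morphisms, and multiplies ranks and relative dimensions by $p$ (\cite[\S7.6]{BLR}, \cite[\S A.5]{CGP}). It fixes the prime bases. The iterate $R^r(X)$ represents $T\mapsto X(\Gamma\times T)$, and is a $\Gamma$-variety with fixed locus $X$. If $M$ is smooth over a prime base, the embedding $\Delta\colon M\to R^r(M)$ has normal bundle $T_M\otimes\rho$.

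\section{Equivariant localization theorem}
The first two results are standard (compare \cite{Bri} for tori). We prove them because $\Gamma$ is not smooth.

A $\Gamma$-variety $Y$ is covered by invariant affine open subschemes, whose rings are graded by $(\Z/p)^r$. We call $Y$ \emph{prime} if it is non-empty and, in all such rings, a product of non-zero homogeneous elements is non-zero. Inverting these elements gives the \emph{generic orbit} $\Spec K$. Here $K_0$ is a field, the non-zero $K_\chi$ are lines over $K_0$, and their indices form a subgroup. A prime $\Gamma$-variety need not be reduced or irreducible.

\begin{lemma}\label{lem:gen}
The $\F_p[u]$-module $\Ch^\Gamma(Y)$ is generated by the classes of the prime invariant closed subschemes of $Y$.
\end{lemma}
\begin{proof}
By noetherian induction and the localization sequence, it suffices to consider a generic orbit $\Spec K$. We may write $\Gamma=H\times H'$, where $H$ acts trivially and $H'$ acts freely with quotient $\Spec K_0$. Then $\Ch^\Gamma(\Spec K)=\Ch^H(\Spec K_0)$ is generated by the fundamental class.
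\end{proof}

\begin{theorem}\label{th:loc}
Let $Y$ be a $\Gamma$-variety, and $i\colon Y^\Gamma\to Y$ its fixed locus.
\begin{enumerate}[(a)]
\item If $Y^\Gamma$ is empty, then $q^{\dim Y+2}$ kills $\Ch^\Gamma(Y)$.
\item If $Y$ is an invariant closed subscheme of some $R^r(X)$, then $i_*$ becomes bijective when $q$ is inverted.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) The generic orbit of a prime subscheme $Y'$ has $K_\chi\neq0$ for some $\chi\neq0$. The line bundle $\chi$ is thus trivial on a dense open subscheme, and $q[Y']$ is supported in smaller dimension. We conclude by Lemma~\ref{lem:gen} and induction.

(b) Surjectivity follows from (a). Embed $X$ as a closed subscheme of a smooth $M$. The self-intersection formula $\Delta^!\circ i_*=\eu(T_M)$ gives injectivity.
\end{proof}

The inverse of $i_*$ defines a map, independent of $M$,
\begin{equation}\label{eq:loc}
\loc=\eu(T_M)^{-1}\circ\Delta^!\colon\Ch^\Gamma(Y)\to\Ch(Y^\Gamma)[u,q^{-1}].
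\end{equation}
It commutes with push-forwards along closed embeddings, and for $r=1$ it factors through $\Chq(Y)$.

\begin{lemma}\label{lem:loc}
Let $f\colon X'\to X$ be a smooth morphism of quasi-projective $\Z$-varieties, and $s$ a section of a vector bundle $E$ on $X$. Then
\[
\loc\circ R(f)^*=\eu(T_f)^{-1}\circ f^*\circ\loc, \qquad \loc\circ R(s)^!=\eu(E)\circ s^!\circ\loc.
\]
\end{lemma}
\begin{proof}
By Theorem~\ref{th:loc} it suffices to test on classes coming from $X$. The scheme $R(f)^{-1}(X)$ is smooth over $X$, and its fixed locus $X'$ is regularly embedded with normal bundle $T_f\otimes\rho$. The self-intersection formula gives the first equality. Over $X$, the bundle $R(E)$ is $E\oplus(E\otimes\rho)$ and $R(s)=(s,0)$, which gives the second.
\end{proof}

\section{A vanishing property of the Weil restriction}
We show that, in large enough dimension and modulo transfers, cycles on $R(X)$ are controlled by the generic points of $X$.

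\begin{lemma}\label{lem:nonint}
Let $Y$ be a prime $\Gamma$-variety which is not an integral scheme. Then $q^{\dim Y+2}[Y]=0$. If $r=1$, then $[Y]$ is a transfer.
\end{lemma}
\begin{proof}
The ring $K$ of the generic orbit is not a field. Choose a non-zero non-invertible element $a=\sum a_\chi$, the sum being over its non-zero homogeneous components. The $a_\chi$ define an equivariant rational map to a projective space whose coordinates have distinct weights. Let $Y'$ be the schematic closure of its graph. A fixed point of $Y'$ would lie over a coordinate point, so that some $a/a_\chi$ would be regular with value one there. As a fixed point is a specialization of every point of $\Spec K$, the element $a$ would be invertible. So $Y'$ has no fixed point. We apply Theorem~\ref{th:loc}, (a) to $Y'$ and push forward.

If $r=1$, then $K=K_0[t]/(t^p-c)$, and $c$ is a $p$-th power since $K$ is not a field. Thus $\Spec K$ is a trivial torsor over $K_0$. If $Y''\subset Y$ is the closure of a section, then $G\times Y''\to Y$ is an isomorphism over the generic orbit, so $[Y]$ is the transfer of $[Y'']$.
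\end{proof}

\begin{lemma}\label{lem:int}
Let $Y$ be an integral invariant locally closed subscheme of $R^r(X)$. Let $V\subset X$ be the reduced closure of its image under evaluation at $1\in\Gamma$. Then $Y\subset R^r(V)$, the generic point of $Y$ lies in $R^r(U)$ for every non-empty open $U\subset V$, and
\[
\dim Y<p^r(\dim V+1).
\]
\end{lemma}
\begin{proof}
The universal morphism $\Gamma\times Y\to X$ is the action $\Gamma\times Y\to Y$ followed by evaluation at $1$. It therefore factors through $V$. It sends $\Gamma\times\Spec\kappa(Y)$ to the generic point of $V$, because the generic orbit of $Y$ is $\Spec\kappa(Y)$. Now take $U$ smooth over a prime base. The dimension of $R^r(U)$ is $p^r\dim V$ if this base is $\Spec\Z$, and $p^r(\dim V+1)-1$ otherwise.
\end{proof}

\begin{theorem}\label{th:vanish}
Let $X$ be a quasi-projective $\Z$-variety of dimension $\leq d$, and $V_j$ its integral closed subschemes of dimension $d$. Let $U_j\subset X$ be pairwise disjoint open neighborhoods of their generic points. For $m\geq pd$,
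\begin{enumerate}[(a)]
\item the map $\bigoplus_j\Chq_m(R(V_j))\to\Chq_m(R(X))$ is surjective;
\item the map $\Chq_m(R(X))\to\bigoplus_j\Chq_m(R(U_j))$ is injective.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $Y$ be the complement in $R(X)$ of $\bigcup R(V_j)$, or of $\bigcup R(U_j)$, with an invariant scheme structure. It suffices to prove that $\Chq_m(Y)=0$. Apply Lemma~\ref{lem:int} to an integral invariant closed subscheme $Y'\subset Y$. The resulting $V$ is none of the $V_j$, so $\dim V<d$ and $\dim Y'<pd$. Hence no prime subscheme of $Y$ of dimension $\geq m$ is integral. We conclude by Lemmas~\ref{lem:gen} and~\ref{lem:nonint}.
\end{proof}

\section{The homological Steenrod operations over the integers}
Until Theorem~\ref{th:Z}, all varieties are quasi-projective over $\Z$.

Let $Z$ be integral of dimension $d$, and $U$ the locus where it is smooth over its prime base. Let $R^\circ(Z)$ be the schematic closure of $R(U)$ in $R(Z)$. We define $P[Z]\in\Chq_{pd}(R(Z))$ by
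\[
P[Z]=\begin{cases}[R^\circ(Z)]&\text{if $Z$ dominates $\Spec\Z$,}\\ w\cdot[R^\circ(Z)]&\text{otherwise.}\end{cases}
\]
The automorphisms of $G$ act on $R^\circ(Z)$ and fix $Z$. So $\loc P[Z]$ is invariant under $u\mapsto cu$ for $c\in\F_p^\times$, and involves only powers of $w$. By homogeneity we may write
\[
\loc P[Z]=\sum_{i\geq0}\St_i[Z]\cdot w^{-d-i}, \qquad \St_i[Z]\in\Ch_{d-i(p-1)}(Z).
\]
By Lemma~\ref{lem:loc}, $\St[Z]$ restricts to $\omega(-T_U)[U]$, hence $\St_0[Z]=[Z]$. Pushing forward and extending linearly, we obtain for each variety $X$ a map $\St$ from the group of cycles on $X$ to $\Ch(X)$.

\begin{lemma}\label{lem:closure}
Let $U\subset X$ be a dense open subscheme, smooth of pure relative dimension $e$ over a prime base. If a homogeneous class $y\in\Ch^G(R(X))$ restricts to $[R(U)]$, then $\loc y=\sum_i\St_i[X]\cdot w^{-e-i}$.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{th:vanish}, (b) to the connected components of $U$. Modulo transfers, $y$ is the sum of the classes $[R^\circ(Z)]$ over the components $Z$ of $X$.
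\end{proof}

Taking $y=R(f)^*[R^\circ(Z)]$ and using Lemma~\ref{lem:loc}, we obtain for every smooth morphism $f$ and every cycle $z$
\begin{equation}\label{eq:smooth}
\St(f^*z)=\omega(-T_f)f^*\St(z).
\end{equation}

\begin{lemma}\label{lem:div}
Let $W$ be integral of dimension $d+1$, and $s$ a non-zero section of a line bundle, with zero scheme $D$ and $[D]=\sum m_V[V]$. Then, in $\Chq_{pd}(R(D))$,
\[
R(s)^!P[W]=\sum_Vc_V \quad\text{with}\quad c_V\in\Chq_{pd}(R(V)).
\]
We may take $c_V=m_VP[V]$ whenever $W$ is regular at the generic point of $V$.
\end{lemma}
\begin{proof}
The decomposition exists by Theorem~\ref{th:vanish}, (a). By (b), the last assertion may be checked near the generic point of $V$.

For functions $f=(f_1,\dots,f_c)$ on a smooth $\Z$-variety $M$, write $\langle f\rangle=R(f)^![R(M)]$. We claim that $\langle f\rangle=P[Z]$ when $f$ generates the ideal of an integral subscheme $Z$ of codimension $c$. Again we may shrink $M$, and assume $Z$ smooth over its prime base. If this is $\Spec\Z$, then $R(f)$ is a regular section with zero scheme $R(Z)$, and the claim holds. Otherwise, note that multiplying $f$ by an invertible matrix changes $R(f)$ by an equivariant automorphism of the bundle. So we may assume that $f_c=\ell$, and that the other $f_i$ define a smooth $\Z$-variety. Since $R(\ell)$ is the section $(\ell,0)$ of $1\oplus\rho$, we obtain $\langle f\rangle=w[R(Z)]$, as claimed.

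After shrinking, we may assume that $W$, $V$ and $D$ are defined in some $M$ by
\[
(f_1,\dots,f_{c-1}),\qquad f=(f_1,\dots,f_c),\qquad f'=(f_1,\dots,f_{c-1},f_c^m),
\]
with $m=m_V$ and $s=f_c^m$. By the claim, we must show that $\langle f'\rangle=m\langle f\rangle$. Using the refined pull-back along $R(f)\colon R(M)\to R(\A^c)$, we may assume that the $f_i$ are the coordinates of $M=\A^c$. Then $d=0$ and $R(V)=\Spec\Z$. By Theorem~\ref{th:vanish}, (a), the class $\langle f'\rangle$ is a multiple of $\langle f\rangle=[V]$. Lemma~\ref{lem:loc} gives $\loc\langle f'\rangle=m[V]$, which determines the multiple.
\end{proof}

\begin{proposition}\label{prop:push}
For every projective morphism $f$ and cycle $z$, we have $f_*\St(z)=\St(f_*z)$.
\end{proposition}
\begin{proof}
We may assume that $f\colon Z'\to Z$ is a surjection of integral varieties and $z=[Z']$. Suppose first that $Z'$ is closed in $W=Z\times\PP^1$, and let $\pi\colon W\to Z$ be the projection. We have $\eu(T_\pi)=w$, and $\pi_*\pi^*=0$. So the case $Z'=W$ follows from \eqref{eq:smooth}.

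Otherwise $f$ is generically finite, of degree $n$ say, and its generic fiber is defined by a binary form of degree $n$. Clearing denominators gives a section $s$ of a line bundle $L=L_0\boxtimes\Oc(n)$, whose divisor is $[Z']+\sum m_j[V_j\times\PP^1]$. As $W$ is regular at the generic point of $Z'$, Lemma~\ref{lem:div} gives
\[
R(s)^!P[W]=P[Z']+\sum_jc_j,\qquad c_j\in\Chq(R(V_j\times\PP^1)).
\]
The open subscheme $R(V_j\times\A^1)$ is an equivariant vector bundle over $R(V_j)$. By homotopy invariance and Theorem~\ref{th:vanish}, (b), the class $c_j$ is thus pulled back from $R(V_j)$. By Lemma~\ref{lem:loc}, $\loc c_j$ is pulled back from $V_j$, and $\pi_*\loc c_j=0$. With $h=c_1(L)$ we have $h^p=c_1(L_0)^p$, and Lemma~\ref{lem:loc} yields
\[
f_*\loc P[Z']=\pi_*\big((h+w^{-1}h^p)\cdot\pi^*\loc P[Z]\big)=n\cdot\loc P[Z].
\]

By induction, the proposition holds when $Z'$ is closed in some $Z\times(\PP^1)^N$. In general embed $Z'$ in $Z\times\PP^k$, in such a way that no coordinate $x_i$ vanishes identically. Let $Z''$ be the closure of the image of the rational map $Z'\dashrightarrow Z\times(\PP^1)^N$ given by all the $x_i/x_j$. In each local ring of $Z''$ the $x_i$ are totally ordered by divisibility, so the birational map $Z''\dashrightarrow Z'$ is a morphism. The case already treated applies to both $Z''\to Z$ and $Z''\to Z'$, and the result follows.
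\end{proof}

\begin{theorem}\label{th:Z}
The maps $\St_i$ respect rational equivalence, extend to all $\Z$-varieties, and satisfy \textup{(a)}, \textup{(b)} and \textup{(c)} of Theorem~\ref{th:main}.
\end{theorem}
\begin{proof}
Let $s$ be a non-zero section of a line bundle $L$ on an integral variety $W$, with zero scheme $D$. Then, in $\Ch(D)$,
\begin{equation}\label{eq:div}
\St[D]=\omega(L)\,s^!\St[W].
\end{equation}
For $W$ normal this follows from Lemmas~\ref{lem:div} and~\ref{lem:loc}. The general case follows by applying Proposition~\ref{prop:push} to the normalization. The image of the right-hand side in $\Ch(W)$ depends only on $L$. Since a rational function is a quotient of two sections of one line bundle, $\St$ vanishes on its divisor.

Properties (a) and (b) have been proved. By \eqref{eq:div}, $\St$ commutes with $t^!$ for any regular function $t$; on a subvariety where $t=0$, both composites vanish. Now let $i^!\colon\Ch(X)\to\Ch(Y)$ be as in (c), and $\pi\colon N|_Y\to Y$ the projection. By \cite[\S\S5.2, 6.2]{Ful}, the class $\pi^*i^!x$ is obtained as follows. Pull $x$ back to $X\times(\A^1-0)$, extend it to the deformation to the normal cone of $Y$ in $X$, apply $t^!$, and push forward from the cone to $N|_Y$. Each step is compatible with $\St$. Hence
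\[
\pi^*i^!\St(x)=\St(\pi^*i^!x)=\pi^*\omega(-N)\St(i^!x),
\]
which gives (c).

For an integral $Z$ which is not quasi-projective, Chow's lemma provides a projective birational morphism $f\colon Z'\to Z$ with $Z'$ integral and quasi-projective. We set $\St[Z]=f_*\St[Z']$. Two choices are dominated by a third, so this is well defined and compatible with proper push-forwards of cycles. Rational equivalence, (b) and (c) then reduce to the quasi-projective case.
\end{proof}

\begin{proposition}\label{prop:cartan}
Let $B$ be a prime base, and $x,y$ cycles on $B$-varieties whose components dominate $B$. Then $\St(x\times_By)=\St(x)\times_B\St(y)$.
\end{proposition}
\begin{proof}
By (a) we may assume that $x=[Z]$ and $y=[Z']$, with $Z$ and $Z'$ quasi-projective. The map $\loc$ respects external products, since its inverse does. We apply Lemma~\ref{lem:closure} to $[R^\circ(Z)]\times_B[R^\circ(Z')]$.
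\end{proof}

For a variable $a$, write $\St(a)=\sum a^i\St_i$, and let $\omega_a$ be the multiplicative class with $\omega_a(L)=1+ac_1(L)^{p-1}$. For $h=c_1(L)$, property (c) applied to the zero section of $L$ gives
\begin{equation}\label{eq:c1}
\St(a)\circ h=(h+ah^p)\circ\St(a).
\end{equation}

\begin{proposition}\label{prop:adem}
The operation $\St$ satisfies the Adem relations. So does $\omega(E)\circ\St$, for every virtual vector bundle $E$.
\end{proposition}
\begin{proof}
Set $b'=b^p/(b-a)^{p-1}$. We shall prove that $\St(a)\circ\St(b')$ is symmetric in $a$ and $b$. Substituting $a=s(s-t)^{p-1}$ and $b=t(s-t)^{p-1}$, this says that $\St(s(s-t)^{p-1})\circ\St(t^p)$ is symmetric in $s$ and $t$. By \cite{BM}, the latter identity is equivalent to the Adem relations. By \eqref{eq:c1}, twisting by a line bundle multiplies $\St(a)\circ\St(b')$ by
\[
1+(a+b')h^{p-1}+a^pb'h^{p^2-1}.
\]
Both $a+b'$ and $a^pb'$ are symmetric, so the second assertion will follow from the splitting principle.

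Let $Z$ be integral and quasi-projective of dimension $d$, with smooth locus $U$ of relative dimension $e$ over its prime base $B$. Put $Y=R(Z)$, so that $R(Y)=R^2(Z)$. Let $v$ be the variable of the factor of $\Gamma=G^2$ which acts on $Y$, and $u$ that of the other factor. We take $a=-u^{1-p}$ and $b=-v^{1-p}$. Let $z\in\Ch^\Gamma_m(R^2(Z))$ be the class of the closure of $R^2(U)$; here $m\geq p^2d$. It is invariant under the exchange of the two factors, so it suffices to prove that
\begin{equation}\label{eq:double}
\loc z=(a^pb')^e\cdot\St(a)\St(b')[Z].
\end{equation}

In what follows the subscript $n$ refers to the factor acting on $Y$. Let $y=[R^\circ(Z)]$. Its image $y_n\in\Ch(Y_n)$ is the class of the closure of $R(U)_n$, which is smooth of relative dimension $pe$ over $Q_n\times B$. The fiber product of $R(Y_n)\to R(Q_n)$ and $\Delta\colon Q_n\to R(Q_n)$ is $R(Y)_n$, as one sees after pulling back to $\A^n-0$. Let $z'\in\Ch^G(R(Y)_n)$ be the image under $\Delta^!$ of the class of the closure of $R(R(U)_n)$. Put $\Theta=\omega_a(T_{Q_n})\circ\St(a)$. Lemma~\ref{lem:closure} and the self-intersection formula give
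\[
\loc z'=a^{pe}\,\Theta(y_n)\quad\text{in }\Ch(Y_n)[u^{\pm1}].
\]
For $n$ large we may view $z'$ in $\Ch^\Gamma_m(R^2(Z))$. By smoothness, it restricts to $[R^2(U)]$. By Lemma~\ref{lem:int}, the complement of $R^2(U)$ has no integral invariant subscheme of dimension $\geq m$. Lemmas~\ref{lem:gen} and~\ref{lem:nonint} then give $q^kz'=q^kz$, with $k$ independent of $n$.

Enlarging $k$, we may assume that $q^kz$ and $v^ky$ are the push-forwards of elements $\xi\in\Ch(Z)[u,v]$ and $\eta\in\Ch(Z)[v]$. Let $j\colon Z\to Y$ be the embedding. In $\Ch(Y_n)[u^{\pm1}]$ we have
\[
j_*\xi=q^ka^{pe}\,\Theta(y_n),\qquad j_*\Theta(\eta)=(v+av^p)^k\,\Theta(y_n),
\]
where $\Theta(xv^i)=(v+av^p)^i\St(a)(x)$ for $x\in\Ch(Z)$, by (b) and \eqref{eq:c1}. This holds for all large $n$, and $j_*\colon\Ch(Z)[v]\to\Ch^G(Y)$ is injective by Theorem~\ref{th:loc}. Therefore
\[
(v+av^p)^k\xi=q^ka^{pe}\,\Theta(\eta).
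\]
Now $\xi=q^k\loc z$ and $\eta=v^kb^e\St(b)[Z]$. The substitution $v\mapsto v+av^p$ takes $b$ to $b'$, and \eqref{eq:double} follows.
\end{proof}

\section{A lifting property of regular rings}
In this section $A$ is a countable regular domain of finite Krull dimension. We shall write it as a quotient of an unramified regular ring. The method combines Mittag-Leffler systems, as in \cite{RG}, with Forster's way of bounding a number of generators by the dimension.

Until Theorem~\ref{th:lift} we assume that $A$ has characteristic zero. Write $A=\Z[x]/I$, with countably many variables $x$, and identify the primes of $A$ with their inverse images in $\Z[x]$. Put $C=I/I^2$ and $F=\Omega_{\Z[x]}\otimes A$. For an $A$-module $M$, the differential defines
\[
H(M)=\ker(C\otimes M\to F\otimes M).
\]
We call a prime $\pp$ \emph{ramified} if $\pp^2A_\pp$ contains a prime number $\ell$. In this case there is an element
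\begin{equation}\label{eq:f}
f=s\ell-h\in I,\qquad s\in\Z[x]-\pp,\quad h\in\pp^2\subset\Z[x].
\end{equation}

\begin{lemma}\label{lem:cot}
The module $C$ is flat, and the cotangent complex $L_{A/\Z}$ is $[C\to F]$. If $\pp$ is not ramified, then $H(\kappa(\pp))=0$. If $\pp$ is ramified, then $f$ defines an element of $H(A/\pp)$, whose image is a basis of $H(\kappa(\qq))$ for every prime $\qq\supset\pp$ not containing $s$.
\end{lemma}
\begin{proof}
Let $\kappa=\kappa(\pp)$. Since $A$ is regular, $L_{\kappa/A}=(\pp\otimes\kappa)[1]$. The group $H_i(L_{\kappa/\Z})$ vanishes for $i\geq2$. For $i=1$ it vanishes in characteristic zero, and is the line spanned by $\ell$ in characteristic $\ell$. By the transitivity triangle, $H_i(L_{A/\Z}\otimes\kappa)$ vanishes for $i\geq2$, and for $i=1$ it has dimension one or zero according as $\pp$ is ramified or not. Noetherian induction, using the inclusions $A/\pp\subset\kappa(\pp)$, shows that $H_i(L_{A/\Z}\otimes M)=0$ for all $M$ and $i\geq2$. This proves the first two sentences of the statement.

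The differential of $f$ vanishes modulo $\pp$. As $\ell\notin\qq^2\Z[x]_\qq$, we have $f\notin\qq^2\Z[x]_\qq$. So $f$ is non-zero in $C\otimes\kappa(\qq)$.
\end{proof}

Thus $H$ is left exact and commutes with filtered colimits. Over a noetherian ring, a functor with these two properties vanishes as soon as it vanishes on the residue fields; we use this twice below.

By Lazard's theorem, $C$ is the colimit of a sequence of finite free modules $C_k$, and we take $C_0=0$. The cokernels $D_k$ of $F^\vee\to C_k^\vee$ form an inverse system of finite modules, and
\[
H(M)=\colim_k\Hom(D_k,M).
\]

\begin{lemma}\label{lem:ML}
For each $k$, the image of $D_m\to D_k$ is independent of $m$ for $m$ large. This stable image $D'_k$ is locally generated by one element.
\end{lemma}
\begin{proof}
By noetherian induction it suffices, for each prime $\pp$, to find $m$ and a non-empty open subset of $\Spec A/\pp$, at whose points the images of the $D_{m'}$ for $m'\geq m$ are equal and cyclic.

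If $\pp$ is not ramified, neither is any prime contained in it, so $H$ vanishes on $A_\pp$-modules. The map $D_k\to(D_k)_\pp$ then vanishes on some $D_m$, and the image of $D_m$ is zero near $\pp$.

Let $\pp$ be ramified. By Cohen's theorem, the completion $\widehat A$ of $A_\pp$ is $\Lambda/(g)$, where $\Lambda$ is a power series ring over a Cohen ring. A lifting $\Z[x]\to\Lambda$ induces a map $C\to(g)/(g^2)\simeq\widehat A$. It gives compatible elements $e_k\in D_k\otimes\widehat A$, and for $\widehat A$-modules $M$ a natural map
\[
H(M)\to M,\qquad(\varphi\colon D_k\to M)\mapsto\varphi(e_k).
\]
This map is injective. Indeed, let $\qq'$ be a prime of $\widehat A$ lying over a ramified prime $\qq$. Since $\Lambda/\ell$ is regular, the element \eqref{eq:f} attached to $\qq$ is not in $\qq'^2\Lambda_{\qq'}$, so it is a unit multiple of $g$ at $\qq'$. By Lemma~\ref{lem:cot} we have injectivity on all residue fields of $\widehat A$, hence on all modules.

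Taking $M=(D_k\otimes\widehat A)/\widehat Ae_k$, we find $m$ such that $D_m\otimes\widehat A$ has image $\widehat Ae_k$. So the image $D$ of $D_m\to D_k$ is cyclic near $\pp$. We were free to increase $k$ beforehand, so we may assume that $f\in H(A/\pp)$ is represented by a map $D_k\to A/\pp$. Let $\qq\supset\pp$ be such that $s\notin\qq$ and $D_\qq$ is cyclic. By Lemma~\ref{lem:cot}, the composite $D_{m'}\to D\to\kappa(\qq)$ is non-zero for every $m'\geq m$. By Nakayama's lemma, $D_{m'}\to D$ is surjective at $\qq$.
\end{proof}

\begin{proposition}\label{prop:lambda}
Let $n=\dim A+1$. There is a linear map $\lambda\colon C\to A^n$ inducing an injection $H(M)\to M^n$ for every $M$. Moreover $C$ is projective.
\end{proposition}
\begin{proof}
The maps $D'_{k+1}\to D'_k$ are surjective. We show that any $n$ generators of $D'_k$ lift to generators of $D'_{k+1}$. Over the support of $D'_k$ arbitrary liftings generate, because $D'_{k+1}$ is locally cyclic. Let $O$ be the complement of this support. Suppose that $j$ liftings have been chosen, and let $O_j$ be the closed subset of $O$ where they do not generate. Over $O$ the kernel of $D'_{k+1}\to D'_k$ is the whole module. So the next lifting can be chosen non-zero in the fibers at the finitely many generic points of $O_j$. Then $O_{j+1}$ is nowhere dense in $O_j$, and $O_n$ is empty.

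We obtain $n$ elements of $\lim D_k$ generating every $D'_k$. The kernels of $C_k^\vee\to D_k$ form a surjective system, so these elements lift to $\lim C_k^\vee=C^\vee$. Let $\lambda$ be the resulting map. A map $D_k\to M$ killing the $n$ elements kills $D'_k$, and is zero in $H(M)$. This is the first assertion.

It follows that $C\to F\oplus A^n$ is universally injective, with flat cokernel. This cokernel is countable, hence a sequential colimit of finite free modules, hence of projective dimension $\leq1$. So $C$ is projective.
\end{proof}

\begin{theorem}\label{th:lift}
Let $A$ be a countable regular domain of finite Krull dimension, of any characteristic. Then $A$ is the quotient by a regular sequence of a finite-dimensional noetherian ring $\widetilde A$ which is flat over $\Z$ with regular fibers.
\end{theorem}
\begin{proof}
The obstruction to deforming a flat algebra along a square-zero extension lies in an $\Ext^2$ of the cotangent complex (\cite[III.2.1.3.3]{Ill}).

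If $A$ has characteristic $\ell>0$, then $L_{A/\F_\ell}=\Omega_A$ is a countable flat module, so these groups vanish. We lift $A$ successively to flat $\Z/\ell^j$-algebras, and take for $\widetilde A$ their limit.

In characteristic zero, $\Ext^2(L_{A/\Z},-)=0$ by Proposition~\ref{prop:lambda}. Form the trivial square-zero extension $(\Z[x]/I^2)\oplus\bigoplus_{i=1}^nAy_i$, and divide it by the elements $g-\sum\lambda_i(g)y_i$ for $g\in I$. This is a flat deformation of $A$ over $\Z[y]/(y)^2$. Extend it successively over the rings $\Z[y]/(y)^j$, and let $\widetilde A$ be the limit. It is $(y)$-adically complete with graded ring $A[y]$. So it is a regular noetherian domain of characteristic zero and of dimension $\dim A+n$, and $y$ is part of a regular system of parameters at each maximal ideal $\mathfrak m$.

It remains to see that a prime number $\ell$ is never in $\mathfrak m^2\widetilde A_{\mathfrak m}$. This is clear if $\mathfrak m/(y)$ is not ramified. Otherwise \eqref{eq:f} gives $s\ell\equiv\sum\lambda_i(f)y_i$ modulo $\mathfrak m^2$, which is non-zero by Lemma~\ref{lem:cot} and Proposition~\ref{prop:lambda}.
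\end{proof}

\section{The homological Steenrod operations over a regular base}
Let first $S=\Spec A$, with $A=\widetilde A/(y)$ as in Theorem~\ref{th:lift}, and put $\widetilde S=\Spec\widetilde A$. Popescu's theorem \cite{Pop1} states that a flat homomorphism of noetherian rings with geometrically regular fibers is a filtered colimit of smooth ones. So $\widetilde A$ is a filtered colimit of smooth $\Z$-algebras $\Lambda$, to which we may lift $y$, and $A$ is the colimit of the rings $\Lambda/(y)$. At the image of a point of $S$, the sequence $y$ is part of a regular system of parameters of $\Lambda$. Hence, if $a_1,\dots,a_k$ define the singular locus of $\Lambda/(y)$, the map to $A$ factors through the regular ring $\Lambda[t_1,\dots,t_k]/(y,\sum a_it_i-1)$. It follows that $S$ is the limit of a sequence of regular connected affine $\Z$-varieties $S_\alpha$, unique up to isomorphism of pro-objects. For local rings such approximations are due to Popescu \cite{Pop2}.

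An $S$-variety $X$ is the limit of $S_\alpha$-varieties $X_\alpha$, obtained from one another by base change. The morphisms $S_\beta\to S_\alpha$ are local complete intersections. Using their refined Gysin maps, we define
\[
\Ch'_d(X)=\colim_\alpha\Ch_d(X_\alpha),
\]
where dimensions are taken over $S_\alpha$. These groups inherit push-forwards, smooth pull-backs, Chern classes and the localization sequence.

The scheme $\widetilde S\times S_\alpha$ is regular and flat over $S_\alpha$, and the graph $\gamma\colon S\to\widetilde S\times S_\alpha$ is a regular closed embedding. Flat pull-back followed by $\gamma^!$ gives maps $\Ch_d(X_\alpha)\to\Ch_d(X)$. By functoriality of Gysin maps (\cite[Proposition~6.6]{Ful}) they induce
\[
\Phi\colon\Ch'_d(X)\to\Ch_d(X).
\]
The map $\Phi$ commutes with the operations just listed, and with $s^!$ for a section $s$ of a vector bundle.

\begin{proposition}\label{prop:cont}
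The map $\Phi$ is bijective, and does not depend on $\widetilde A$.
\end{proposition}
\begin{proof}
Let $Z$ be an integral $S$-variety of dimension $d$, with generic point $\eta$. Near $\eta$, it is defined in some $\A^n_S$ by a regular system of parameters of the local ring at $\eta$. For $\alpha$ large, the same equations define $Z_\alpha$ near the image $\eta_\alpha$, and are part of a regular system of parameters there. So $\Spec\kappa(\eta)$ is the limit of regular connected neighborhoods $O\subset Z_\alpha$ of $\eta_\alpha$, of dimension $d$ over $S_\alpha$. As there is no excess, the transition maps are the pull-backs along the morphisms $O'\to O$ of regular schemes, and $\Phi[O]=[Z]$ near $\eta$.

The colimit of the groups $\Ch_e(O)$ is $\F_p$ for $e=d$, and zero for $e>d$. It is also zero for $e<d$. Indeed, let $x\in\Ch_e(O)$, and let $V$ be the closure of $\eta_\alpha$ in $O$. Shrinking $O$, we may assume that $V$ is regular, and then that the class $x|_V$, of positive codimension, vanishes. Some $O'\to O$ factors through $V$, and kills $x$.

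We now use the localization sequence and noetherian induction. They show first that $\Ch'_e(X)=0$ for $e>\dim X$. They show next that $\Ch'_d(Z)=\F_p$, with a generator $\theta[Z]$ restricting to the classes $[O]$. Finally they show that the resulting map $\theta$, from $d$-cycles modulo $p$ on $X$ to $\Ch'_d(X)$, is surjective. The class $\Phi\theta(z)$ is the class of $z$. In particular $\Phi$ is bijective in degree $d$ when $\dim X\leq d$.

Let $W\subset X\times\PP^1$ be integral of dimension $d+1$ and dominant over $\PP^1$. Applying the last statement to the fibers $W_0$ and $W_\infty$, we get $\theta[W_0]=0^!\theta[W]$ and $\theta[W_\infty]=\infty^!\theta[W]$. These have the same image in $\Ch'_d(X)$. So $\theta$ factors through $\Ch_d(X)$, and is inverse to $\Phi$. Its definition does not involve $\widetilde A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We may assume that the bases are connected. We write $\St^\Z$ for the operation of Theorem~\ref{th:Z}.

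\emph{Countable affine bases.} Let $T_{S_\alpha}$ be the virtual tangent bundle of $S_\alpha$ over $\Z$. By (b) and (c) over $\Z$, the operations
\begin{equation}\label{eq:rel}
\omega(T_{S_\alpha})\circ\St^\Z\colon\Ch(X_\alpha)\to\Ch(X_\alpha)
\end{equation}
commute with the transition maps, and fix $[S_\alpha]$. By Proposition~\ref{prop:cont} they define $\St$ on $\Ch(X)$. Proper morphisms, smooth quasi-projective morphisms and regular functions $t$ descend to some $S_\alpha$. So (a) and (b) hold, and $\St$ commutes with $t^!$. This implies (c), by the deformation argument in the proof of Theorem~\ref{th:Z}. Property (e) follows from Proposition~\ref{prop:adem}.

Let $S'\to S$ be a flat morphism of such bases, and $X'=X\times_SS'$. Each $S'\to S_\alpha$ factors through some $S'_\beta$, and the Gysin maps give a map $\Ch'(X)\to\Ch'(X')$ commuting with the operations. It corresponds under $\Phi$ to the flat pull-back. Indeed, for $Z$ integral, the image of $\theta[Z]$ is a class of top dimension on $Z'=Z\times_SS'$. It equals $[Z']$, because the equations of $Z$ at its generic point remain a regular sequence at the generic points of $Z'$. This gives (d).

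\emph{Affine bases.} Let $S=\Spec A$. Every countable subset of $A$ lies in a countable subring $A_0$ over which $A$ is faithfully flat. To see this, adjoin to a countable subring, for each finite linear system over it, generators of the module of homogeneous solutions in $A$, and a solution in $A$ if there is one. Repeat countably many times, and use the equational criterion of flatness. Such a ring $A_0$ is noetherian and regular, with $\dim A_0\leq\dim A$, and the inclusions between these rings are flat. Subvarieties and rational functions descend to some $A_0$. So $\Ch(X)$ is the colimit, along flat pull-backs, of the Chow groups of the models of $X$ over the rings $A_0$. The operations and (a)--(e) pass to this colimit. For (d), note that a flat map $A\to A'$ sends each $A_0$ flatly into some $A'_0$.

\emph{General bases.} A base $S$ has an ample family of line bundles. By the Jouanolou--Thomason theorem (\cite[Proposition~4.4]{Wei}), there is a torsor $S_1\to S$ under a vector bundle with $S_1$ affine. The pull-back $\Ch(X)\to\Ch(X\times_SS_1)$ is bijective, by the projective bundle theorem applied to the projective completion of the torsor. We use it to define $\St$. Let $S'\to S$ be flat, and $S'_1\to S'$ such a torsor. Then $S'_1\times_SS_1$ is affine, flat over $S_1$, and a torsor under a vector bundle over $S'_1$. This proves the independence of $S_1$, and (d). Properties (a), (b), (c) and (e) can be checked over $S_1$.

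\emph{External products.} Let $S=\Spec k$ for a field $k$. The cycles $x$ and $y$ come from cycles $x_0$ and $y_0$ flat over an affine integral scheme $S_0$, which is smooth over a prime base $B$ and dominated by $S$. Over $S_0$ the operation is $\omega(T_{S_0})\circ\St^\Z$. Let $\delta\colon S_0\to S_0\times_BS_0$ be the diagonal. By Proposition~\ref{prop:cartan} and (c), the operation takes $\delta^!(x_0\times_By_0)$ to $\delta^!(\St(x_0)\times_B\St(y_0))$. Pulling back to $k$ and using (d), we obtain (f).
\end{proof}

\begin{remark}\label{rem:compare}
Properties (a)--(d) determine $\St$ on proper push-forwards of fundamental classes of regular quasi-projective varieties. Over a field of characteristic not $p$, these classes generate $\Ch(X)$ by Gabber's theorem on alterations of degree prime to $p$ (\cite[Expos\'e~X]{ILO}). So we recover the operations of \cite{Bro}.

Let now $p=2$, over any field. Every cycle is a combination of push-forwards of classes of normal quasi-projective varieties $Z$, and $\St_1[Z]$ is determined by its restriction to the regular locus. There it is the first Chern class of the virtual tangent bundle. The same description applies to the operation of \cite{H1}, which is therefore the reduction of $\St_1$ modulo torsion.
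\end{remark}

We now show that regularity of the base is needed. The ring below is Cohen--Macaulay, hence universally catenary, so Chow groups over it have their usual properties.

\begin{proposition}\label{prop:counter}
Let $p=2$. There is a two-dimensional factorial noetherian local ring $A$ such that no operation $\St_1$ on separated $A$-schemes of finite type satisfies the formulas imposed by \textup{(b)} and \textup{(c)}, even modulo torsion.
\end{proposition}
\begin{proof}
Let $C$ be a smooth conic over $\Q$ with no rational point, and $L=T_C^{\otimes2}$. The ring $\bigoplus H^0(C,L^{\otimes n})$ is normal of dimension two, and generated in degree one. By \cite{Hei}, a complete local $\Q$-algebra of depth at least two is the completion of a factorial noetherian local ring. Let $A$ be such a ring for the completion of this graded ring at the vertex.

Let $Y$ be the blow-up of the closed point of $\Spec A$. Its exceptional divisor $i\colon C\to Y$ has normal bundle $L^\vee$, and generates the divisor class group of $Y$ since $A$ is factorial. By (c), the class $\St_1[C]=c_1(L^\vee)+i^*\St_1[Y]$ is a multiple of $c_1(L)=2c_1(T_C)$, hence is zero. By (b) for $C\to\Spec\Q$, it equals $c_1(T_C)$. This class has degree two, and all closed points of $C$ have even degree. So it is not divisible by two, even modulo torsion.
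\end{proof}

\section{Steenrod squares and the Nash blow-up}
Let $Z$ be an integral variety of Krull dimension $e$ over a perfect field. Its \emph{Nash blow-up} $\nu\colon\widetilde Z\to Z$ is the closure of the smooth locus in the Grassmannian of rank $e$ quotients of $\Omega_Z$. The dual of the universal quotient is the \emph{Nash tangent bundle} $\widetilde T$.

\begin{theorem}\label{th:nash}
Let $p=2$, and let $Z$ be an integral quasi-projective variety over a perfect field $k$ of characteristic two. Then, in $\Ch(Z)$,
\[
\St[Z]=\nu_*\big(c(\widetilde T)^{-1}[\widetilde Z]\big).
\]
In particular the right-hand side, extended linearly to cycles, respects rational equivalence and commutes with projective push-forwards.
\end{theorem}
\begin{proof}
Assume first that $k=\F_2$, and embed $Z$ as a closed subscheme of a smooth $k$-variety $M$. As a scheme, $G_k$ is the spectrum of the ring of dual numbers. So $R(M)$ is the tangent bundle $T_M$, the fixed locus is the zero section, and $R^\circ(Z)$ is a cone in $T_M|_Z$. This cone is the birational image of the subbundle $\widetilde T\subset\nu^*T_M$. It coincides with its own normal cone along $Z$, inside the normal bundle $T_M\otimes\rho$. Therefore
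\[
\Delta^![R^\circ(Z)]=\nu_*\big(\eu(\nu^*T_M/\widetilde T)[\widetilde Z]\big).
\]
By \eqref{eq:loc} we get $\loc[R^\circ(Z)]=\nu_*(\eu(\widetilde T)^{-1}[\widetilde Z])$, and we set $u=1$.

In general, $Z$ comes from a quasi-projective variety $Z_0$ over a smooth affine integral $\F_2$-variety $S_0$ dominated by $\Spec k$. Since $k$ is perfect, $\Spec k\to S_0$ factors through the Frobenius morphism of $S_0$, and we may replace $Z_0$ by its Frobenius pull-back. Then $\Omega_{Z_0/\F_2}=\Omega_{Z_0/S_0}\oplus\Omega_{S_0}|_{Z_0}$. Shrinking $S_0$, we may assume that $Z_0$ is integral. Its Nash blow-ups over $\F_2$ and over $S_0$ coincide, and the two Nash tangent bundles differ by the summand $T_{S_0}$. The first case and \eqref{eq:rel} give the formula over $S_0$, and Theorem~\ref{th:main}, (d) gives it over $k$.
\end{proof}

\begin{remark}
The formula is special to characteristic two. For the cuspidal plane cubic, $\St_1[Z]$ has even degree by (a). The bundle $\widetilde T$ has degree four in characteristic two, and degree three in every other characteristic.
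\end{remark}

\end{document}
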